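\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Mode locking of reaction fronts in time-periodic incompressible flows and a devil's staircase for propagation speeds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that reaction fronts in time-periodic incompressible flows are mode locked at positive molecular diffusivity. The reaction is analytic, positive and degenerate at zero, for example $u^2(1-u)$. For almost every choice of parameters in the oscillating vortex chain, the front speed is a devil's staircase as a function of the reaction rate: it has a plateau at every positive rational value and at no other value. The same holds for a generic smooth space-time periodic flow in any dimension $N\ge2$, in every rational direction. We construct fronts of prescribed speed from a regularized front equation and find the propagation speed by comparison. We then show that the media in which a given plateau collapses form an analytic set. This reduces the problem to a singular limit, where a grazing orbit of an ordinary differential equation keeps the plateau open.
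\end{abstract}

\section{Introduction}

The response of reaction fronts to periodically forced flows has been studied numerically and experimentally for more than twenty years. A front is \emph{mode locked} if it crosses $p$ spatial periods of the flow in $q$ forcing periods, and keeps doing so when the parameters are changed slightly. Cencini, Torcini, Vergni and Vulpiani \cite{CTVV} found a staircase of locked speeds in computations for a chain of oscillating vortices. Paoletti and Solomon \cite{PS} observed locking in the laboratory, and Locke, Mahoney and Mitchell \cite{LMM} explained it through invariant manifolds of the front dynamics. The theory in \cite{CTVV,LMM} treats the front as a sharp interface governed by the G-equation. It is not evident that locking survives diffusion: in the computations of Liu, Xin and Yu \cite{LXY} it disappears when viscosity is added to the G-equation. To our knowledge, it has remained open whether the underlying reaction-diffusion-advection equation has even one locked speed in the vortex chain. We show that it has all of them.

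We study the equation
\begin{equation}\label{eq}
u_t=\nabla\cdot(D\nabla u)+b\cdot\nabla u+\gamma f(u),\qquad x\in\Sigma:=\R\times\T^{N-1},
\end{equation}
where $\T=\R/\Z$ and $\gamma>0$ is the reaction rate. A \emph{medium} is a pair $P=(D,b)$, where $D(x,t)$ is a $C^2$ field of symmetric positive definite matrices and $b(x,t)$ is a $C^1$ vector field. Both are $1$-periodic in every variable, and
\begin{equation}\label{flow}
\nabla\cdot b=0,\qquad \int_{\T^N\times\T}b\,dx\,dt=0 .
\end{equation}
The media form an open convex subset $\cP$ of a Banach space. The main results concern constant $D$, but variable $D$ and the case $N=1$ are needed in the proofs. The function $f$ is real analytic near $[0,1]$, and
\begin{equation}\label{reac}
f(0)=f(1)=0,\qquad f>0\ \text{ in }(0,1),\qquad f'(0)=0,\qquad f'(1)<0 .
\end{equation}
Examples are $f(u)=u^m(1-u)$ with an integer $m\geq2$. Away from $[0,1]$ we extend $f$ smoothly, with bounded derivatives.

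\begin{definition}
Let $u$ solve \eqref{eq} with $u(x,0)=\mathbf 1_{\{x_1<0\}}$, and put
\[
\underline c=\sup\Big\{c':\lim_{t\to\infty}\inf_{x_1\le c't}u=1\Big\},\qquad
\overline c=\inf\Big\{c':\lim_{t\to\infty}\sup_{x_1\ge c't}u=0\Big\}.
\]
If $\underline c=\overline c$, the common value $c(P,\gamma)$ is the propagation speed.
\end{definition}

By comparison, these numbers are nondecreasing in $\gamma$. They are the same for all data with values in $[0,1]$ that equal $1$ far to the left and $0$ far to the right.

\begin{definition}
A front with speed $c>0$ is an entire classical solution $0<V<1$ of \eqref{eq} such that, with $s=x_1-ct$, we have $V\to1$ uniformly as $s\to-\infty$, and $V\le Ce^{-\lambda s}$ for some $C,\lambda>0$. When the speed is $r=p/q$ in lowest terms, a function is called periodic if it is invariant under $(x,t)\mapsto(x+pe_1,t+q)$. The locking interval $I_r(P)$ is the set of $\gamma$ for which a periodic front with speed $r$ exists.
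\end{definition}

\begin{definition}\label{stair}
The medium $P$ has a devil's staircase if the following hold.
\begin{itemize}
\item[(i)] The speed $c(P,\gamma)$ exists for all $\gamma>0$. As a function of $\gamma$ it is continuous, nondecreasing, and maps $(0,\infty)$ onto $(0,\infty)$.
\item[(ii)] For each rational $r>0$, the set $\{\gamma:c(P,\gamma)=r\}$ equals $I_r(P)$ and is a compact interval of positive length. If $\gamma$ is in its interior, then $c(P',\gamma')=r$ for all $(P',\gamma')$ near $(P,\gamma)$.
\item[(iii)] Each positive irrational value is taken exactly once.
\end{itemize}
\end{definition}

In such a medium the speed is rational and locally constant on an open dense set of reaction rates.

Our first result concerns the oscillating vortex chain. Here $N=2$, $D=\operatorname{diag}(d_1,d_2)$, and
\begin{equation}\label{chain}
b=A\Big(S\cos2\pi x_2,\ -\frac{\partial_1S}{2\pi}\sin2\pi x_2\Big),\qquad S(x_1,t)=\sin2\pi(x_1-B\sin2\pi t).
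\end{equation}
The solution $u$ is even in $x_2$, so it also solves the problem in the channel $0<x_2<1/2$ with no-flux walls. Suppose that a vortex pair has length $\ell$, the channel has width $w$, the forcing period is $T$, the diffusivity is $\kappa$, and the peak longitudinal velocity is $U$. Then $d_1=\kappa T/\ell^2$, $d_2=\kappa T/(4w^2)$ and $A=UT/\ell$. The speed $p/q$ means $p$ vortex pairs in $q$ periods.

\begin{theorem}\label{main1}
Let $f$ satisfy \eqref{reac} and let $B>0$. For all $(d_1,d_2,A)\in(0,\infty)^3$ outside a countable union of closed sets of measure zero, the vortex chain \eqref{chain} has a devil's staircase.
\end{theorem}

Our second result says that this behavior is typical. For a primitive vector $k\in\Z^N$, choose a unimodular integer matrix $M$ with first row $k$. The change of variables $x'=Mx$ turns
\begin{equation}\label{iso}
u_t=\Delta u+b\cdot\nabla u+\gamma f(u),\qquad u(x,0)=\mathbf 1_{\{k\cdot x<0\}},\qquad x\in\R^N,
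\end{equation}
into \eqref{eq} with the constant matrix $D=MM^T$. The speed in the direction $k/|k|$ is $c/|k|$.

\begin{theorem}\label{main2}
Let $f$ satisfy \eqref{reac} and let $N\ge2$. In the space of $C^\infty$ periodic flows satisfying \eqref{flow}, there is a residual set of flows for which \eqref{iso} has a devil's staircase for every primitive $k\in\Z^N$.
\end{theorem}

Let us compare these results with earlier work. Fronts in general space-time periodic flows were constructed by Nolen, Rudd and Xin \cite{NRX}; see also \cite{Wein,Nadin}, and \cite{BH} for steady flows. For KPP reactions, \cite{NRX} gives the speed as $\min_{\lambda>0}(\mu_0(\lambda)+\gamma f'(0))/\lambda$, where $\mu_0$ is a principal eigenvalue independent of $\gamma$. This is strictly increasing in $\gamma$, so KPP fronts have no plateaus. It is also observed in \cite{NRX} that an exactly periodic front must have rational speed, which is regarded there as exceptional. Under \eqref{reac} it turns out to be the rule.

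The closest rigorous results on locking that we know concern other models. Bistable fronts in steady media can be pinned at speed zero \cite{Xin,DHZ}, and their phase dynamics is related to circle flows in \cite{DLX}. Resonant speeds have been studied for the Hele-Shaw problem in space-time periodic media \cite{Pozar} and for driven Frenkel--Kontorova chains \cite{HQZ}. The prototype is the theory of circle maps \cite{Arnold}. Even there the opening of all plateaus is not automatic: in the overdamped Josephson equation only the integer ones open \cite{BKT}.

We take two ideas from \cite{NRX}. The first is to regularize the degenerate front equation and recover compactness from monotonicity in the phase variable. The second is to determine the speed by comparison in the original evolution equation. We fix the speed and treat $\gamma$ as the unknown. The new step is to prove that the media for which $I_r$ is a single point form an analytic subset of $\cP$, with no smallness assumption. It is then enough to open $I_r$ at one point of an analytic family, and that point may lie in an extreme parameter range.

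Section 2 constructs fronts. Section 3 describes the locking intervals and the staircase. Section 4 opens the intervals and proves Theorems \ref{main1} and \ref{main2}. Section 5 treats the limiting ordinary differential equation, and Section 6 lists the limitations of the results. We use freely the parabolic maximum principle, interior Schauder and $L^p$ estimates \cite{Lieb}, and monotone iteration and the Krein--Rutman theorem for periodic-parabolic problems \cite{Hess}.

\section{Existence of Fronts: Prescribed Speed}

The aim of this section is the following result.

\begin{theorem}\label{exist}
For every $P\in\cP$ and $c>0$, there is $\gamma>0$ for which \eqref{eq} has a front with speed $c$. If $c$ is rational, the front can be taken periodic. If $c_n\to r$ with $r>0$ rational, the fronts with speeds $c_n$ can be chosen so that their rates $\gamma_n$ have a limit point in $I_r(P)$.
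\end{theorem}

\subsection{Exponential Tails}

Write $\cL u=u_t-\nabla\cdot(D\nabla u)-b\cdot\nabla u$. On $\T^N\times\T$, the kernel of the adjoint of $\cL$ consists of the constants. By \eqref{flow} there is therefore a function $\chi$ on $\T^N\times\T$, with mean zero, such that $\cL(x_1+\chi)=0$. It depends continuously on $P$. Fix
\[
K\ge1+\max D(e_1+\nabla\chi)\cdot(e_1+\nabla\chi),\qquad M_f=\sup_{0<v\le1}f(v)/v .
\]
The same $K$ may be used for all nearby media. Given $c>0$, put $s=x_1-ct$, $z=s+\chi$ and $\lambda_0=c/(2K)$. Since $\cL z=-c$,
\begin{equation}\label{expo}
\cL e^{-\lambda z}\ge\tfrac12c\lambda\,e^{-\lambda z}\qquad(0<\lambda\le\lambda_0).
\end{equation}

\begin{lemma}\label{tail}
Let $w$ be a bounded solution of $\cL w=aw$, with $a$ bounded, in the region specified below.
\begin{itemize}
\item[(i)] Suppose that $a\le c\lambda/4$ and $|w|\le Ce^{-\lambda s}$ in $\{s\ge R\}$, for some $\lambda\in(0,\lambda_0]$. Then
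$|w|\le e^{2\lambda_0\|\chi\|_\infty}e^{-\lambda_0(s-R)}\sup_{s=R}|w|$ in this region.
\item[(ii)] If $\sup a<0$ in $\{s\le R\}$, then $w\to0$ uniformly as $s\to-\infty$.
\end{itemize}
In both cases, $w$ is positive in the region if it is positive on $\{s=R\}$.
\end{lemma}

\begin{proof}
Put $g=e^{-\lambda z}$ in case (i) and $g=1$ in case (ii). Then $(\cL-a)g\ge\eta g$ for some $\eta>0$. Let $v\le Cg$ be a subsolution of $\cL-a$ with $v\le0$ on $\{s=R\}$. Comparison from time $t_0$ gives $v\le Ce^{-\eta(t-t_0)}g$, and letting $t_0\to-\infty$ gives $v\le0$.

Apply this to $\pm w$ minus a multiple of $e^{-\lambda_0z}$ in case (i), and to $\pm w$ minus a multiple of $e^{\lambda's}$, with $\lambda'>0$ small, in case (ii). For positivity, apply it to $-w$ and use the strong maximum principle.
\end{proof}

Let $V$ be a front with speed $c$. Since $f'(0)=0$, the coefficient $a=\gamma f(V)/V$ tends to zero as $s\to\infty$. Lemma \ref{tail}(i) and Schauder estimates give
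\begin{equation}\label{decay}
V+|V_t|+|\nabla V|+|\nabla^2V|\le C\min(1,e^{-\lambda_0s}).
\end{equation}
If $\gamma M_f\le c\lambda_0/4$, the lemma would apply for every $R$, and letting $R\to-\infty$ would give $V=0$. Hence
\begin{equation}\label{glow}
\gamma>c^2/(8KM_f).
\end{equation}
Finally, $V$ stays away from $0$ and $1$ when $s$ is bounded. Otherwise a limit of integer translates of $V$ would contradict the strong maximum principle.

\subsection{Regularized Equation: Bounded Slab}

For a function $U(s,y,\tau)$ with $(y,\tau)\in\T^N\times\T$, put $\widetilde\nabla=e_1\partial_s+\nabla_y$ and
\[
\widetilde\cL U=U_\tau-cU_s-\widetilde\nabla\cdot(D\widetilde\nabla U)-b\cdot\widetilde\nabla U .
\]
This is the action of $\cL$ on $U(x_1-ct-\sigma,x,t)$, for any constant $\sigma$. The operator is degenerate. Following \cite{NRX}, we add diffusion in $s$ and consider, for $L>1$,
\begin{equation}\label{slab}
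\widetilde\cL U-L^{-1}U_{ss}=\gamma f(U)\quad(|s|<L),\qquad U|_{s=-L}=1,\quad U|_{s=L}=0 .
\end{equation}

\begin{lemma}\label{slablem}
There are positive constants $\gamma_0<\gamma_1$, $\theta$, $C$, $\lambda$ with the following property. For all large $L$ and some $\gamma\in[\gamma_0,\gamma_1]$, problem \eqref{slab} has a solution $0\le U\le1$ that decreases in $s$ and satisfies
\[
\max_{y,\tau}U(0,y,\tau)=\theta,\qquad U\le Ce^{-\lambda s}.
\]
The constants can be chosen uniformly for $c$ in a compact subset of $(0,\infty)$.
\end{lemma}

\begin{proof}
For each $\gamma$, monotone iteration between $0$ and $1$ gives a solution, and $0<U<1$ for $|s|<L$. We use the sliding method of \cite{BN}. For two solutions $U,U'$, the inequality
\[
U(s+h,\cdot)<U'(s,\cdot)\qquad(-L\le s\le L-h)
\]
holds for $h$ near $2L$. Decrease $h$. A first contact with $h>0$ cannot occur at either end. An interior contact is excluded by the strong maximum principle and periodicity in $\tau$. So the inequality holds for all $h\in(0,2L)$. The solution is therefore unique and decreasing in $s$, and by compactness it is continuous in $\gamma$.

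By the choice of $K$, inequality \eqref{expo} also holds for $\widetilde\cL-L^{-1}\partial_s^2$. Define $\gamma_0$ by $\gamma_0M_f=c\lambda_0/4$. For $\gamma=\gamma_0$, comparison with a multiple of $e^{-\lambda_0z}$ gives $U(0,\cdot)\le Ce^{-\lambda_0L}$.

Next take a smooth function $w$ on $(-\infty,0]$, with $0<w\le1/2$ for $s<0$, such that $w=1/2$ for $s\le-1$ and $w=e^{-\Lambda s}-1$ near $s=0$. If $\Lambda$ is large, then $\widetilde\cL w-L^{-1}w''\le0$ near $s=0$. Elsewhere $f(w)$ has a positive lower bound. So $w$ is a subsolution for some $\gamma_1>\gamma_0$ independent of $L$. Sliding $w(s-h)$ from $h=-L$ to $h=1$ gives $U(0,\cdot)\ge1/2$ for $\gamma=\gamma_1$.

Choose $\theta\in(0,1/2)$ with $\gamma_1f(v)\le c\lambda_0v/4$ on $[0,\theta]$. For large $L$, the intermediate value theorem gives $\gamma\in[\gamma_0,\gamma_1]$ with $\max U(0,\cdot)=\theta$. Then $U\le\theta$ for $s\ge0$, and comparison gives $U\le Ce^{-\lambda_0s}$. For uniformity in $c$, use the least value of $c$ in the definitions of $\lambda_0,\gamma_0,\theta$, and the greatest in those of $\Lambda,\gamma_1$.
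\end{proof}

\subsection{Removal of the Regularization}

Fix $\eta\in C_c^\infty(1,2)$ with $\eta\ge0$ and $\int\eta=1$.

\begin{lemma}\label{limit}
Let $c_n\to c>0$, $\gamma_n\to\gamma>0$, $0\le\eps_n\to0$, and $L_n\to\infty$, where $L_n=\infty$ is allowed. Let $u^n(\sigma,x,t)\in[0,1]$ be nondecreasing in $\sigma$ and satisfy
\begin{gather}
\cL u^n-\eps_n\partial_\sigma^2u^n=\gamma_nf(u^n)\quad\text{in distributions, for }|x_1-c_nt-\sigma|<L_n,\label{h1}\\
u^n(\sigma,x+me_1,t+l)=u^n(\sigma-m+c_nl,x,t)\qquad(m,l\in\Z),\label{h2}\\
u^n\le Ce^{-\lambda(x_1-c_nt-\sigma)},\qquad \max_{0\le x_1,t\le1}\int\eta\,u^n\,d\sigma\ge\theta .\label{h3}
\end{gather}
Then a subsequence converges almost everywhere to a function $u$ with the same properties for $c$, $\gamma$, $\eps=0$ and $L=\infty$. Moreover, $u(0,\cdot,\cdot)$ is a front with speed $c$, which is periodic if $c$ is rational.
\end{lemma}

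\begin{proof}
For any test function $\phi(\sigma)$, the average $v^n=\int\phi\,u^n\,d\sigma$ satisfies
\[
\cL v^n=\int\big(\eps_n\phi''u^n+\gamma_n\phi f(u^n)\big)\,d\sigma
\]
on any given compact set, once $n$ is large. The right side is bounded, so the $v^n$ are locally equicontinuous. Along a subsequence they converge locally uniformly, for every $\phi$. Thus for each $(x,t)$ the monotone functions $u^n(\cdot,x,t)$ converge in distributions, and hence at all but countably many $\sigma$. So $u^n\to u$ almost everywhere, and \eqref{h1}--\eqref{h3} pass to the limit.

The limit equation has no derivative in $\sigma$. By Fubini's theorem and parabolic regularity, $u_\sigma=u(\sigma,\cdot,\cdot)$ is a classical solution of \eqref{eq} for almost every $\sigma$. Taking limits from the right, we may assume that this and \eqref{h2} hold for every $\sigma$.

As $\sigma\to\infty$, the functions $u_\sigma$ increase locally uniformly to a solution, which is $1$-periodic in all variables by \eqref{h2}. Integration over a cell shows that $f$ vanishes on this solution, so it is identically $0$ or $1$. It is not $0$, by \eqref{h3}. Using \eqref{h2} again, we get $u_0\to1$ uniformly as $x_1-ct\to-\infty$. The bound \eqref{h3} and the strong maximum principle show that $u_0$ is a front. If $c=p/q$, take $(m,l)=(p,q)$ in \eqref{h2}.
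\end{proof}

\begin{proof}[Proof of Theorem \ref{exist}]
Extend the solution of Lemma \ref{slablem} by $1$ for $s<-L$ and by $0$ for $s>L$. Apply Lemma \ref{limit} to $U(x_1-ct-\sigma,x,t)$, along a sequence $L\to\infty$ for which the rates converge. The second condition in \eqref{h3} holds because $x_1-ct-\sigma<0$ when $0\le x_1,t\le1$ and $\sigma>1$. This proves the first two statements. For the last one, apply Lemma \ref{limit} again, with $\eps_n=0$, to the families just obtained for the speeds $c_n$.
\end{proof}

\section{Propagation Speed and Locking Intervals}

By Theorem \ref{exist}, $I_r(P)$ is never empty. Define the exceptional set
\[
\cE_r=\{P\in\cP: I_r(P)\text{ is a single point}\}.
\]
We prove two results in this section.

\begin{theorem}\label{analytic}
The set $\cE_r$ is closed. Let $G\subset\R^d$ be open and connected, and let $\pi:G\to\cP$ be real analytic. Then $\pi^{-1}(\cE_r)$ either equals $G$ or has Lebesgue measure zero.
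\end{theorem}

\begin{theorem}\label{criterion}
If $P\notin\cE_r$ for every rational $r>0$, then $P$ has a devil's staircase.
\end{theorem}

\subsection{Barriers}

Let $w$ be a bounded $C^{2,1}$ function on $\Sigma\times\R$, and let $s=x_1-ct$. We call $w$ a \emph{lower barrier} with speed $c$ if
\[
\cL w\le\gamma f(w),\qquad w\le1,\qquad w<0\ \text{ for large }s,\qquad w\ge\tfrac12\ \text{ for large }-s .
\]
We call it an \emph{upper barrier} with speed $c$ if, for some $C,\lambda>0$,
\[
\cL w\ge\gamma f(w),\qquad 0\le w\le Ce^{-\lambda s},\qquad w\ge1\ \text{ for large }-s .
\]

\begin{lemma}\label{compare}
A lower barrier with speed $c$ gives $\underline c\ge c$, and an upper barrier with speed $c$ gives $\overline c\le c$. If there are periodic barriers of both kinds with speed $r$, then $\gamma\in I_r(P)$.
\end{lemma}

\begin{proof}
An entire solution with values in $[1/2,1]$ equals $1$, by comparison with $v'=\gamma f(v)$. By compactness, a solution that is at least $1/2$ for large $-s$ therefore tends to $1$ as $s\to-\infty$ and $t\to\infty$. The first statement follows, since an integer translate of the barrier lies below, respectively above, the initial datum $\mathbf 1_{\{x_1<0\}}$.

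For the second statement, translate the barriers $\underline w,\overline w$ so that $\max(\underline w,0)\le\overline w$. Let $u$ be the solution with initial datum $\max(\underline w(\cdot,0),0)$. Then $u(x+jpe_1,t+jq)$ is nondecreasing in $j$ and lies between the barriers. Its limit is a periodic front.
\end{proof}

We now make barriers out of fronts, by a perturbation of the type used in \cite{FM}. Put
\[
\rho=(1+e^{\lambda z})^{-1},\qquad \lambda=\lambda_0/2 .
\]
As in \eqref{expo}, we have $\cL\rho\ge\frac12c\lambda\rho(1-\rho)$. Let $V$ be a front with speed $c$, and let $\gamma>0$ be arbitrary. Since $f'(0)=0$ and $f'(1)<0$, there are $\nu,R>0$ such that
\begin{equation}\label{rho}
(\cL-\gamma f'(V))\rho\ge\nu\rho\qquad\text{for }|s|\ge R .
\end{equation}
By \eqref{decay}, we also have $V/\rho\to0$ as $s\to\infty$.

\begin{lemma}\label{barrier}
Let $V$ be a front with speed $c$ for $(P,\gamma_*)$. Take the upper sign if $\gamma<\gamma_*$ and the lower sign if $\gamma>\gamma_*$. For small $\eps>0$, the function $w=V\pm\eps\rho$ satisfies
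\begin{equation}\label{margin}
\pm(\cL w-\gamma f(w))\ge\tfrac12\eps\nu\rho .
\end{equation}
It is an upper, respectively lower, barrier for all $(P',\gamma')$ near $(P,\gamma)$. It is periodic if $V$ is.
\end{lemma}

\begin{proof}
We have
\[
\pm(\cL w-\gamma f(w))=|\gamma_*-\gamma|f(V)+\eps(\cL-\gamma f'(V))\rho+O(\eps^2\rho^2).
\]
For $|s|\ge R$, use \eqref{rho}. For $|s|\le R$, the first term has a positive lower bound. This proves \eqref{margin}. By \eqref{decay}, the quantities $w$, $\nabla w$, $\nabla^2w$ and $f(w)$ are $O(\rho)$, so the sign in \eqref{margin} survives small changes of $(P,\gamma)$. The other barrier properties follow from the limits of $V$ and of $V/\rho$.
\end{proof}

\begin{corollary}\label{open}
Suppose that $\gamma_1<\gamma<\gamma_2$ and $\gamma_1,\gamma_2\in I_r(P)$. Then $\gamma'\in I_r(P')$ and $c(P',\gamma')=r$ for all $(P',\gamma')$ near $(P,\gamma)$. In particular, $I_r(P)$ is an interval and $\cE_r$ is closed.
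\end{corollary}

This is immediate from Lemmas \ref{compare} and \ref{barrier}. At irrational speeds we can say more, by the closing argument familiar from circle maps.

\begin{lemma}\label{closing}
Suppose that there is a front with irrational speed $c$ for $(P,\gamma_*)$. Then $\underline c>c$ for $\gamma>\gamma_*$, and $\overline c<c$ for $\gamma<\gamma_*$.
\end{lemma}

\begin{proof}
Let $\gamma>\gamma_*$ and take $w=V-\eps\rho$ as in Lemma \ref{barrier}. Choose integers $n_j\to\infty$ whose fractional parts $\{cn_j\}$ strictly decrease. Put
\[
w_j(x,t)=w(x+\lfloor cn_j\rfloor e_1,t+n_j),\qquad 0\le t\le1 .
\]
By \eqref{decay} and the uniform limit of $V$ at $s=-\infty$, a subsequence of $w_j/\rho$ converges uniformly. Choose $i<j$ such that $\|(w_i-w_j)/\rho\|_\infty$ is small and $n=n_j-n_i\ge2$. With $m=\lfloor cn_j\rfloor-\lfloor cn_i\rfloor$, we have $m-cn=\{cn_i\}-\{cn_j\}>0$.

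Let $\beta(t)\in[0,1]$ be smooth, equal to $0$ for $t\le n_j+1/3$ and to $1$ for $t\ge n_j+2/3$. For $n_i+1\le t\le n_j+1$, put
\[
W(x,t)=(1-\beta)\,w(x,t)+\beta\,w(x-me_1,t-n),
\]
and extend $W$ by $W(x+me_1,t+n)=W(x,t)$. The interpolation produces an error of size $O(|w_i-w_j|)$ in the equation, which \eqref{margin} absorbs. So $W$ is a lower barrier with speed $m/n>c$.

For $\gamma<\gamma_*$, use $V+\eps\rho$ and increasing fractional parts.
\end{proof}

\subsection{Analyticity of the Exceptional Set}

Fix $r=p/q$ and put $Q=\Sigma\times(0,q)$. Let $V$ be a periodic solution with values in $[0,1]$ that tends to $0$ as $s\to\infty$ and to a constant $V_-$ as $s\to-\infty$. By \eqref{flow}, the flux of $b$ through a cross section of $\Sigma$ has zero time average. Integrating the equation over $Q$ therefore gives
\begin{equation}\label{mass}
\gamma\int_Qf(V)=pV_- .
\end{equation}
For a periodic front, multiplication by $V$ gives
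\[
\int_QD\nabla V\cdot\nabla V=\gamma\int_QVf(V)-\frac p2\le\frac p2 .
\]
Let $d>0$ be a lower bound for the eigenvalues of $D$. Following an argument of Heinze that is also used in \cite{NRX}, we obtain
\[
q\int_0^1\sqrt{f}\le\int_Q\sqrt{f(V)}\,|\partial_1V|\le\frac{p}{\sqrt{2d\gamma}} .
\]
Together with \eqref{glow}, this yields
\begin{equation}\label{range}
I_r(P)\subset[r^2/C_1,\ C_1r^2],
\end{equation}
where $C_1$ is independent of $r$ and locally uniform in $P$.

Fix $P$. Let $X$ and $Y$ be the Banach spaces of periodic functions $v$ for which $v/\rho$ is bounded in the parabolic H\"older norm of order $2+\frac12$ and $\frac12$, respectively. Periodic fronts for media near $P$ belong to $X$. Choose $\theta\in(0,1)$ such that $C_1r^2f(v)\le r\lambda_0v/4$ on $[0,\theta]$. We call a periodic front \emph{normalized} if
\[
V\le\theta\ \text{ for }s\ge0,\qquad \max_{-1\le s\le0}V\ge\theta .
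\]
Every periodic front has a normalized integer translate.

\begin{lemma}\label{compact}
Let $P_n\to P$, and let $V_n$ be normalized periodic fronts for $(P_n,\gamma_n)$. Then a subsequence of $(V_n,\gamma_n)$ converges in $X\times\R$ to $(V,\gamma)$, where $V$ is a normalized periodic front for $(P,\gamma)$. In particular, $I_r(P)$ is compact.
\end{lemma}

\begin{proof}
Lemma \ref{tail}(i) gives $V_n\le Ce^{-\lambda_0s}$, uniformly in $n$. By \eqref{range} and Schauder estimates, along a subsequence $\gamma_n\to\gamma>0$, and $V_n$ converges locally to a nonzero periodic solution $V$ with the same bound.

By \eqref{mass} and Fatou's lemma, $\int_Qf(V)<\infty$. Since $V$ is uniformly Lipschitz, $f(V)\to0$ as $s\to-\infty$. So $V$ has a limit $V_-\in\{0,1\}$ there. As $f(V)\not\equiv0$, identity \eqref{mass} forces $V_-=1$. Thus $V$ is a normalized front.

It now follows from \eqref{mass} that $\int_Qf(V_n)\to\int_Qf(V)$. Hence the integral of $f(V_n)$ over $Q\cap\{s<-R\}$ is small when $R$ and then $n$ are large. The uniform Lipschitz bound makes $f(V_n)$ uniformly small for $s\le-R-1$. Since $V_n$ is close to $1$ at $s=-R-1$, it stays close to $1$ in that whole region. Therefore $(V_n-V)/\rho\to0$ uniformly. The $V_n$ are bounded in $X$, so interpolation gives convergence in $Y$. Schauder estimates for $V_n-V$ then give convergence in $X$.
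\end{proof}

\begin{lemma}\label{regular}
Suppose that $I_r(P)=\{\gamma\}$. Let $V$ be any periodic front for $(P,\gamma)$, and put $\cA=\cL-\gamma f'(V)$. Then
\begin{equation}\label{border}
(v,\xi)\mapsto\big(\cA v-\xi f(V),\ v(0,0)\big)
\end{equation}
is an isomorphism from $X\times\R$ onto $Y\times\R$.
\end{lemma}

\begin{proof}
Take $\nu,R$ from \eqref{rho}. Let $k(s)\ge0$ be smooth, positive exactly for $|s|<R+1$, and so large for $|s|\le R$ that $(\cA+k)\rho\ge\nu\rho$ everywhere. Then the evolution generated by $\cA+k$ contracts the norm $\|v/\rho\|_\infty$ at rate $\nu$. With Schauder estimates, this shows that $\cA+k:X\to Y$ is invertible. By the strong maximum principle, the inverse maps nonzero nonnegative functions to positive ones. Multiplication by $k$ is compact from $X$ to $Y$. So $\cA$ is Fredholm of index zero, and so is \eqref{border}.

The operator $\mathcal T=(\cA+k)^{-1}k$ is compact and strongly positive on periodic H\"older functions on $\{|s|\le R+1\}$. By the Krein--Rutman theorem, its spectral radius $\Lambda>0$ is a simple eigenvalue, with a positive eigenfunction $\varphi$ and a strictly positive eigenfunctional $\varphi^*$. The function $\varphi$ extends to a positive element of $X$ with
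\[
\cA\varphi=(\Lambda^{-1}-1)k\varphi .
\]
By Lemma \ref{tail}, $\varphi/\rho\to0$ as $s\to\pm\infty$.

Suppose that $\Lambda\ne1$. Take a constant $m$ of large modulus, with the sign of $\Lambda^{-1}-1$. Then $\psi=\rho+m\varphi$ satisfies $\cA\psi\ge\nu\rho$ everywhere, and $\psi/\rho\to1$ as $s\to\pm\infty$. Since
\[
\cL(V\pm\eps\psi)-\gamma f(V\pm\eps\psi)=\pm\eps\cA\psi+O(\eps^2\rho^2),
\]
for small $\eps$ the functions $V\pm\eps\psi$ are periodic upper and lower barriers for all rates near $\gamma$. By Lemma \ref{compare}, this contradicts $I_r(P)=\{\gamma\}$. Hence $\Lambda=1$.

Now let $\cA v=\xi f(V)$ and $v(0,0)=0$. Then $v-\mathcal Tv=\xi(\cA+k)^{-1}f(V)$. Applying $\varphi^*$ gives $\xi=0$. So $v$ is a multiple of $\varphi$, and $v(0,0)=0$ gives $v=0$. The map \eqref{border} is injective, and therefore bijective.
\end{proof}

\begin{proof}[Proof of Theorem \ref{analytic}]
Closedness was shown in Corollary \ref{open}. Let $I_r(P)=\{\gamma\}$, and let $V$ be a normalized periodic front for $(P,\gamma)$. Write $\cL'$ for the operator of the medium $P'$. The map
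\[
(v,\gamma',P')\mapsto\cL'v-\gamma'f(v)\in Y
\]
is real analytic near $(V,\gamma,P)$ in $X\times\R\times\cP$. Indeed, $f(v)/v$ is analytic near $[0,1]$, and the bounded H\"older functions form a Banach algebra.

By Lemma \ref{regular} and the analytic implicit function theorem, the zeros of this map near $(V,\gamma,P)$ are given by
\[
v=v(\omega,P'),\qquad\gamma'=\Gamma(\omega,P').
\]
Here $\omega=v(0,0)$ ranges over a small interval, and $\Gamma$ is analytic. After shrinking the neighborhood, all these zeros are periodic fronts. To see this, fix $R$ large. Then $0<v<1$ for $|s|\le R$, by closeness to $V$. Lemma \ref{tail}(i) applies to $v$ for $s\ge R$, and Lemma \ref{tail}(ii) applies to $1-v$ for $s\le-R$.

By Lemma \ref{compact}, finitely many of these neighborhoods cover all normalized periodic fronts for $P$. By the same lemma, they also cover all normalized periodic fronts, with their rates, for every $P'$ in a small ball about $P$. Call the corresponding functions $\Gamma_1,\dots,\Gamma_J$. In that ball, $I_r(P')$ is exactly the set of all values $\Gamma_j(\omega,P')$. Thus, near $P$, the set $\cE_r$ is the common zero set of the analytic functions
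\[
P'\mapsto\Gamma_i(\omega,P')-\Gamma_j(\omega',P').
\]

Now compose with $\pi$. Each point of $\pi^{-1}(\cE_r)$ is the center of a ball in which either all these functions vanish identically, or one of them does not. In the first case the ball lies in $\pi^{-1}(\cE_r)$. In the second case it meets $\pi^{-1}(\cE_r)$ in a null set. It follows that the interior of $\pi^{-1}(\cE_r)$ is both open and closed in $G$. If this interior is empty, only the second case occurs, and the set is null.
\end{proof}

\subsection{The Staircase}

\begin{proof}[Proof of Theorem \ref{criterion}]
Write $I_r(P)=[\gamma_r^-,\gamma_r^+]$, where $\gamma_r^-<\gamma_r^+$. By Lemmas \ref{compare} and \ref{barrier},
\[
\underline c\ge r\ \text{ if }\gamma>\gamma_r^-,\qquad \overline c\le r\ \text{ if }\gamma<\gamma_r^+ .
\]
For every $\gamma$ and $r$, at least one of these applies. So no positive rational lies strictly between $\underline c$ and $\overline c$. By \eqref{range}, both numbers are positive and finite. Hence the speed exists. It is nondecreasing in $\gamma$ and takes every positive rational value, so it is continuous and onto. This is (i) of Definition \ref{stair}.

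By Corollary \ref{open} and continuity, the speed equals $r$ on $I_r(P)$, and it is stable in the interior of this interval. Let $\gamma>\gamma_r^+$. The last part of Theorem \ref{exist} gives a front with speed $c_n>r$ and rate $\gamma_n<\gamma$. Thus $c(P,\gamma)\ge c_n>r$. In the same way, $c(P,\gamma)<r$ for $\gamma<\gamma_r^-$. This proves (ii).

Property (iii) follows from Theorem \ref{exist} and Lemma \ref{closing}.
\end{proof}

\section{Opening of the Locking Intervals}

Fix $r=p/q$. By Theorem \ref{analytic}, we need only one medium outside $\cE_r$ in each family. We first find one in dimension one, with variable diffusivity. We then realize that diffusivity by the dispersive effect of a flow \cite{Taylor}.

\subsection{Thin Fronts in One Dimension}

In this subsection $N=1$, and $S$ is the function in \eqref{chain}.

\begin{proposition}\label{thin}
For every $B>0$, there are $\delta,\eps>0$ such that the one-dimensional medium $\big(\eps(\delta^2+S^2),0\big)$ is not in $\cE_r$.
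\end{proposition}

\begin{proof}
Put $H=(\delta^2+S^2)^{1/2}$. Lemma \ref{ode} below provides $\delta>0$, numbers $0<\kappa_-<\kappa_+$, and functions $\zeta_\pm$ such that
\[
\zeta_\pm'=\kappa_\pm H(\zeta_\pm,t),\qquad\zeta_\pm(t+q)=\zeta_\pm(t)+p .
\]
Fix $c\in(\kappa_-,\kappa_+)$, and carry out the construction of Section 2 with $D=1$ and $b=0$. By uniqueness, the solutions of \eqref{slab} then depend on $s$ alone. We obtain $g>0$ and a nonincreasing profile $\Phi$ with
\[
\Phi''+c\Phi'+gf(\Phi)=0,\qquad\Phi(-\infty)=1,\qquad\Phi(\infty)=0 .
\]
The strong maximum principle gives $\Phi'<0$. The profile decays exponentially at $+\infty$. By \eqref{decay} and $f'(1)<0$, the derivatives $\Phi'$ and $\Phi''$ decay exponentially at both ends.

With $\gamma=g/\eps$, the equation reads $\mathcal Rv=0$, where
\[
\mathcal Rv=\eps v_t-\eps^2(H^2v_x)_x-gf(v).
\]
For either sign, drop the subscripts on $\zeta_\pm$ and $\kappa_\pm$, and set
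\[
h(t)=H(\zeta(t),t),\qquad y=\frac{x-\zeta(t)}{\eps},\qquad\xi=\frac{y}{h(t)},\qquad\varrho=\frac1{1+e^{\lambda y}} .
\]
Choose $\lambda>0$, independent of $\eps$, so small that $\lambda\max H^2\le\kappa_-\delta/4$, that $\Phi(\xi)/\varrho\to0$ as $y\to\infty$, and that $(1+|\xi|)(|\Phi'|+|\Phi''|)\le C\varrho$. Since $\zeta'=\kappa h$ and $|H^2/h^2-1|\le C\eps|\xi|$, we have
\begin{align*}
\mathcal R[\Phi(\xi)]&=-\kappa\Phi'-\eps\xi\frac{h'}h\Phi'-\frac{H^2}{h^2}\Phi''-\eps\frac{(H^2)_x}{h}\Phi'-gf(\Phi)\\
&=(\kappa-c)|\Phi'|+O(\eps\varrho).
\end{align*}
Also $|\varrho_{yy}|\le\lambda|\varrho_y|$. Hence, for small $\eps$,
\[
\eps\varrho_t-\eps^2(H^2\varrho_x)_x\ge\big(\kappa\delta-\lambda\max H^2-C\eps\big)|\varrho_y|\ge\tfrac12\kappa_-\delta\lambda\,\varrho(1-\varrho).
\]
Let $E$ be the left side minus $gf'(\Phi)\varrho$. As in \eqref{rho}, there are constants $\nu,R,C$, independent of $\eps$, such that $E\ge\nu\varrho$ for $|y|\ge R$ and $E\ge-C$ everywhere. For $v^\pm=\Phi(\xi)\pm\eta\varrho$, we get
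\[
\pm\mathcal Rv^\pm=|\kappa_\pm-c|\,|\Phi'|+\eta E+O\big((\eta^2+\eps)\varrho\big)\ge\tfrac12\eta\nu\varrho ,
\]
provided that first $\eta$ and then $\eps$ are chosen small.

Since $f(v^\pm)=O(\varrho)$, the signs persist when $g$ is changed slightly. The functions $\zeta_\pm-rt$ are $q$-periodic. So $v^+$ and $v^-$ are periodic upper and lower barriers with speed $r$, for an interval of rates. Lemma \ref{compare} completes the proof.
\end{proof}

\subsection{From Variable Diffusion to Incompressible Flow}

Let $N\ge2$, let $D$ be constant, and let $\alpha(x_1,t)$ be smooth and $1$-periodic. For an integer $n\ge1$, the flow
\[
b_n=\Big(n\alpha\cos2\pi nx_2,\ -\frac{\partial_1\alpha}{2\pi}\sin2\pi nx_2,\ 0,\dots,0\Big)
\]
satisfies \eqref{flow}. Put $\overline D=D_{11}+\alpha^2/(8\pi^2D_{22})$.

\begin{proposition}\label{lift}
Suppose that the one-dimensional medium $(\overline D,0)$ is not in $\cE_r$. Then $(D,b_n)\notin\cE_r$ for all large $n$. If $N=2$ and $D$ is diagonal, then also $\big(\operatorname{diag}(D_{11},n^2D_{22}),\,nb_1\big)\notin\cE_r$ for all large $n$.
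\end{proposition}

\begin{proof}
Write $x=x_1$. In the first case put $y=nx_2$, and in the second put $y=x_2$. In both cases, on functions of $(x,y,t)$, we have
\[
\cL=\partial_t-D_{11}\partial_x^2-2nD_{12}\partial_x\partial_y-n^2D_{22}\partial_y^2-n\mathcal B,\qquad
\mathcal B=\alpha\cos(2\pi y)\,\partial_x-\frac{\alpha_x}{2\pi}\sin(2\pi y)\,\partial_y .
\]
Take $\gamma$ in the interior of $I_r(\overline D,0)$. Let $w=V\pm\eps\rho$ be either of the periodic barriers that Lemma \ref{barrier} gives for the one-dimensional equation. Since $\overline D$ is smooth, each derivative of $w$ is $O(\rho)$.

We correct $w$ as in the perturbed test function method \cite{Evans}. Set
\[
w_1=\frac{\alpha w_x\cos2\pi y}{4\pi^2D_{22}},\qquad F=2D_{12}\partial_x\partial_yw_1+\mathcal Bw_1 .
\]
Then $D_{22}\partial_y^2w_1+\mathcal Bw=0$. The function $F$ is a trigonometric polynomial in $y$, with mean
\[
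\langle F\rangle=\frac{\alpha(\alpha w_x)_x+\alpha\alpha_xw_x}{8\pi^2D_{22}}=\frac{(\alpha^2w_x)_x}{8\pi^2D_{22}} .
\]
Let $w_2$ be the solution with mean zero in $y$ of $D_{22}\partial_y^2w_2=\langle F\rangle-F$. Put $W=w+n^{-1}w_1+n^{-2}w_2$. Then $W-w=O(\rho/n)$ and
\[
\cL W-\gamma f(W)=w_t-(\overline Dw_x)_x-\gamma f(w)+O(\rho/n).
\]
Inequality \eqref{margin} has a margin proportional to $\rho$. So do the other inequalities required of a barrier, by the form of $w$. Hence, for large $n$, both corrected functions are periodic barriers for all rates near $\gamma$. Lemma \ref{compare} gives the result.
\end{proof}

\subsection{Proofs of the Main Results}

\begin{proof}[Proof of Theorem \ref{main1}]
Fix $r$, and take $\delta,\eps$ from Proposition \ref{thin}. Apply the second part of Proposition \ref{lift} with
\[
D=\operatorname{diag}(\eps\delta^2,1),\qquad\alpha=(8\pi^2\eps)^{1/2}S ,
\]
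so that $\overline D=\eps(\delta^2+S^2)$. It shows that the vortex chain with
\[
(d_1,d_2,A)=\big(\eps\delta^2,\ n^2,\ n(8\pi^2\eps)^{1/2}\big)
\]
is not in $\cE_r$ for large $n$. The medium depends linearly on $(d_1,d_2,A)$. By Theorem \ref{analytic}, the parameters for which it lies in $\cE_r$ form a relatively closed null subset of $(0,\infty)^3$. Take the union over all rational $r>0$ and apply Theorem \ref{criterion}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Fix $k$ and $r$. The change of variables $x'=Mx$ is an isomorphism of the space of smooth periodic flows satisfying \eqref{flow}. So we may work with \eqref{eq} and a fixed constant matrix $D$.

Take $B=1$, and consider the one-dimensional media $(\beta_0+\beta_1S^2,0)$ with $\beta_0,\beta_1>0$. By Proposition \ref{thin} and Theorem \ref{analytic}, almost all of them lie outside $\cE_r$. Choose such a medium with $\beta_0>D_{11}$. The function
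\[
\alpha=\big(8\pi^2D_{22}(\beta_0-D_{11}+\beta_1S^2)\big)^{1/2}
\]
is smooth, and $\overline D=\beta_0+\beta_1S^2$. Proposition \ref{lift} gives a smooth flow $b_*$ with $(D,b_*)\notin\cE_r$.

Let $b$ be any smooth periodic flow satisfying \eqref{flow}. By Theorem \ref{analytic}, the line $\tau\mapsto(D,b+\tau(b_*-b))$ meets $\cE_r$ only for a null set of $\tau$. So the flows with $(D,b)\notin\cE_r$ are dense in the $C^\infty$ topology. They also form an open set. Intersect over all $k$ and $r$, and apply Theorem \ref{criterion}.
\end{proof}

\section{Appendix: Properties of the Interface Equation}

\begin{lemma}\label{ode}
Let $B>0$ and $r=p/q>0$. There is $\delta>0$ such that, for two distinct values of $\kappa>0$, the equation
\[
\zeta'=\kappa\big(\delta^2+\sin^22\pi(\zeta-B\sin2\pi t)\big)^{1/2}
\]
has a solution with $\zeta(t+q)=\zeta(t)+p$.
\end{lemma}

\begin{proof}
Put $Z=\zeta-B\sin2\pi t$, and shift time by $3/4$. The equation becomes
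\begin{equation}\label{Z}
Z'=\kappa G_\delta(Z)-2\pi B\sin2\pi t,\qquad G_\delta(Z)=(\delta^2+\sin^22\pi Z)^{1/2}.
\end{equation}
We allow $\delta=0$, in which case the right side is still Lipschitz in $Z$. Let $Z_\eta$ be the solution with $Z_\eta(0)=\eta$.

The displacement $Z_\eta(q)-\eta$ is continuous in $(\eta,\kappa,\delta)$ and vanishes for $\kappa=0$. It is strictly increasing in $\kappa$, because $G_\delta(Z_\eta)$ cannot vanish identically when $B>0$. It also tends to infinity with $\kappa$. Indeed, $Z'\ge-2\pi B$ at all times, and $Z'\ge\kappa G_0(Z)+\pi B$ on a fixed subinterval of $(0,1)$. On that subinterval, the time needed to advance by one is at most $\int_0^1(\kappa G_0+\pi B)^{-1}dZ$, which tends to zero.

Hence there is a unique $\kappa(\eta,\delta)>0$ for which the displacement equals $p$, and it is continuous in $(\eta,\delta)$. For this value, $Z_\eta(t+q)=Z_\eta(t)+p$ for all $t$. It suffices to prove that $\kappa(\cdot,0)$ is not constant, since the same is then true for small $\delta>0$.

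Suppose that $\kappa(\cdot,0)\equiv\kappa$, and write $G=G_0=|\sin2\pi Z|$. For $\eta>0$, put
\[
h_\eta=Z_\eta-Z_0,\qquad m_\eta=\frac{G(Z_0+h_\eta)-G(Z_0)}{h_\eta}.
\]
Then $h_\eta'=\kappa m_\eta h_\eta$, so $\eta/C\le h_\eta\le C\eta$ on $[0,q]$. Since $h_\eta(q)=h_\eta(0)$, we have $\int_0^qm_\eta\,dt=0$. As $\eta\downarrow0$, the quotient $m_\eta$ converges boundedly to the right derivative $m_0=G'_+(Z_0)$. Therefore
\begin{equation}\label{zero}
\int_0^q(m_\eta-m_0)\,dt=0\qquad\text{for all }\eta>0 .
\end{equation}

The function $G+2\pi^2Z^2$ is convex, so $m_\eta-m_0\ge-C\eta$ on $[0,q]$. On the other hand, the orbit $Z_0$ grazes the corner of $G$ at $t=0$. By \eqref{Z},
\[
Z_0(t)=-2\pi^2Bt^2+O(t^3).
\]
So there is $c_1>0$ such that $-h_\eta/2\le Z_0<0$ for $0<t<c_1\sqrt\eta$, when $\eta$ is small. At those times $m_\eta\ge0$, while $m_0=-2\pi\cos2\pi Z_0\le-\pi$. Thus
\[
\int_0^q(m_\eta-m_0)\,dt\ge\pi c_1\sqrt\eta-Cq\eta>0
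\]
for small $\eta$. This contradicts \eqref{zero}.
\end{proof}

\section{Conclusions}

Mode locking occurs in the reaction-diffusion-advection equation itself, at every positive rational speed, for almost every oscillating vortex chain and for generic space-time periodic flows. The thin fronts and narrow channels of Section 4 only supply one good point in each family. Analyticity then carries the conclusion to almost all parameter values.

Some media must be excluded: when $b=0$ and $D$ is constant, the speed is proportional to $\sqrt\gamma$. The method does not decide whether a prescribed medium, or a prescribed aspect ratio of the vortices, is exceptional. It gives no lower bound on the lengths of the plateaus and does not show that they have full measure. We have not proved that the solution with step data converges in shape to a periodic front. Finally, the analyticity of $f$ is used in Theorem \ref{analytic}, so reactions with an ignition temperature are not covered.

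\end{document}
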